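\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,esint}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ee}{\mathfrak{e}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RCD}{RCD}
\newcommand{\rrm}{r_{\Rm}}

\newtheorem*{Question}{Question}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\title{Regularity and compactness of weakly Ricci flat spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a regularity theory for weak solutions of the equation $\Ric = 0$ that are not assumed to be smooth anywhere, or to be limits of smooth objects.
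A weak solution is a non-collapsed $\RCD(0,n)$ space in which the volumes of $r$-balls are Euclidean, on average, up to a relative error $O(r^{2+\alpha})$ for some $\alpha>0$.
We show that such a space is a smooth Ricci flat manifold away from a closed set of codimension $\geq 3$, and of codimension $\geq 4$ in the orientable case.
We also show that these spaces form a compact class under volume non-collapsing.
The exponent $2$ and both codimensions are optimal.

The main step is an $\eps$-regularity theorem, which plays the role of Allard's theorem for this equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Introduction}
Minimal surfaces and mean curvature flow have an intrinsic notion of weak solution.
It is preserved under limits, and by the theorems of Allard and Brakke \cite{All,Bra} a weak solution is smooth wherever its density is close to one.
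For Einstein metrics and Ricci flows the situation is different.
There is a deep structure theory, due to Anderson, Cheeger, Colding and Naber \cite{And,CC96,CC97,CN13,CN15} in the static case and to Bamler \cite{Bam18,Bam20} in the parabolic case.
But it is a theory of \emph{limits of smooth solutions}, and it takes its $\eps$-regularity theorem from the approximating sequence.

The distinction is visible in \cite{Bam18}.
There, blow-ups of Ricci flows with bounded scalar curvature converge to singular spaces that are Ricci flat on their regular part.
To analyze them one needs to know that every ball of almost Euclidean volume has a smooth center.
This property, called $Y$-regularity, is a hypothesis in the structure theory of \cite{Bam17}, and in \cite{Bam18} it is extracted from the flows by a long argument.
Bamler points out that a synthetic description of the curvature at the singular points is lacking, and he proposes these limits as a testing ground for a synthetic notion of Ricci flow.
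Recent preprints show that flows with bounded scalar curvature do become singular in high dimensions \cite{OAa}, although not in dimension four \cite{OAb}.

We study the static case of this problem.

\begin{Question}
Is there an intrinsic condition on a metric space that expresses the equation $\Ric = 0$, admits singularities, survives non-collapsed limits, and forces smoothness away from a small set?
\end{Question}

The inequality $\Ric \geq 0$ has a well established synthetic form, the $\RCD(0,n)$ condition.
For the opposite inequality there are proposals by Naber \cite{Nab} and Sturm \cite{Stu}, and Erbar and Sturm proved rigidity results for cones \cite{ES}.
We do not know of a theorem that derives smoothness from one of these conditions.

Once $\Ric \geq 0$ is known, it suffices to ask that the scalar curvature vanish, and scalar curvature is measured by volumes of balls.
Write $m$ for the $n$-dimensional Hausdorff measure, $\omega_n$ for the volume of the Euclidean unit ball, and
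\[ D_r(x) := 1 - \frac{m(B(x,r))}{\omega_n r^n}. \]
On a smooth manifold $D_r = \frac{R}{6(n+2)} r^2 + O(r^4)$.
We will require the \emph{integral} of $D_r$ to vanish to some order greater than two.
Integrals of this kind were studied by Kapovitch, Lytchak and Petrunin \cite{KLP}.

Two familiar routes to regularity are closed in this setting.
Anderson's argument rescales at a point where the harmonic radius is minimal, so it needs this radius to be positive to begin with.
The other route is the elliptic system for the metric in harmonic coordinates, which is governed by the identity $\triangle |\nabla u|^2 = 2 |\nabla^2 u|^2$ for harmonic $u$.
But this identity holds weakly on every two-dimensional cone, however close the cone is to the plane.
It therefore has no $\eps$-regularity theory of its own.
Our proof combines it with the volume condition through an inequality that links three different scales.

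\subsection{Statement of the main results}
Throughout, $n \geq 3$.
The terms \emph{regular part} $\RR$, \emph{curvature radius} $\rrm$ and \emph{codimension} are defined in section~\ref{sec:term}.

\begin{Definition}\label{Def:weak}
A non-collapsed $\RCD(0,n)$ space $X$ is \emph{weakly Ricci flat} if there is an $\alpha > 0$ such that for every bounded set $B \subset X$
\begin{equation}\label{eq:H}
 \int_B D_r \, dm = O(r^{2+\alpha}) \qquad \text{as } r \to 0 .
\end{equation}
\end{Definition}

No bound on the implied constant is assumed, and none of the estimates below depends on it.

\begin{Theorem}[Structure]\label{Thm:structure}
For a non-collapsed $\RCD(0,n)$ space $X$ the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $X$ is weakly Ricci flat.
\item $X$ is a smooth Ricci flat manifold away from a closed set of codimension $>2$.
\end{enumerate}
If they hold, then:
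\begin{enumerate}[label=(\alph*)]
\item There is an $\eps = \eps(n) > 0$ such that $D_r(x) \leq \eps$ implies $\rrm(x) \geq \eps r$.
\item If $m(B(p,r)) \geq v r^n$ for some $v>0$, then for all $s, \eta \in (0,1)$
\[ m \big( \{ \rrm < s r \} \cap B(p,r) \big) \leq C(n,v,\eta)\, s^{3-\eta} r^n . \]
In particular, the singular set has Minkowski dimension $\leq n-3$.
\item If $\RR$ is orientable, then (b) holds with $s^{4-\eta}$ in place of $s^{3-\eta}$, and the singular set has Minkowski dimension $\leq n-4$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Compactness]\label{Thm:compact}
Let $(X_i,p_i)$ be weakly Ricci flat spaces of dimension $n$ with $m(B(p_i,1)) \geq v > 0$.
Then a subsequence converges in the pointed Gromov--Hausdorff sense to a weakly Ricci flat space.
The convergence is smooth on the regular part of the limit.
\end{Theorem}

The exponents cannot be improved.
The product of $\IR^{n-2}$ with a flat cone of angle $<2\pi$ satisfies \eqref{eq:H} with $\alpha = 0$.
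It violates (b), and it violates (a) if the angle is close to $2\pi$.
The spaces $\IR^{n-3} \times \IR^3/\pm 1$ and $\IR^{n-4} \times \IR^4/\pm 1$ are weakly Ricci flat, and they show that the codimensions in (b) and (c) are attained.

The implication from (ii) to (a) is a removable singularity theorem.
In the language of \cite{Bam17,Bam18}, consider a Ricci flat singular space that is $\RCD(0,n)$ and has singularities of some codimension $\mathbf{p}_0 > 2$.
Once its removable singular points are filled in, it is automatically $Y(n)$-regular at all scales, whatever its origin.

Both theorems rest on the following local result.

\begin{Theorem}[$\eps$-regularity]\label{Thm:epsreg}
For every $\alpha > 0$ there is an $\eps = \eps(n,\alpha) > 0$ with the following property.
Let $X$ be a non-collapsed $\RCD(0,n)$ space, $p \in X$ and $r_0 > 0$, and assume that
\begin{enumerate}[label=(\roman*)]
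\item $D_{r_0}(p) \leq \eps$,
\item the bound \eqref{eq:H} holds for $B = B(p,r_0)$.
\end{enumerate}
Then $B(p,\eps r_0)$ is a smooth Ricci flat manifold, on which $|{\Rm}| \leq (\eps r_0)^{-2}$.
\end{Theorem}

Passing to cones, we obtain the corresponding statement for positive Einstein metrics.

\begin{Corollary}\label{Cor:Einstein}
Let $X$ be a non-collapsed $\RCD(n-1,n)$ space, and let $V(r)$ be the volume of an $r$-ball in the unit $n$-sphere.
Assume that for some $\alpha>0$
\[ \int_X \Big( 1 - \frac{m(B(x,r))}{V(r)} \Big) dm(x) = O(r^{2+\alpha}). \]
Then, away from a closed set of Minkowski dimension $\leq n-3$, the space $X$ is a smooth manifold with $\Ric = (n-1)g$.
\end{Corollary}

These results fall short of a full answer to the problem raised in \cite{Bam18}, because they concern static solutions only.
We do not define weak Ricci flows, and we do not continue flows past singular times.
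We also leave open the case of negative Einstein constant, and the question of whether $O(r^{2+\alpha})$ can be relaxed to $o(r^2)$.

\subsection{Outline of the proof}
We measure the failure of a ball $B(x,r)$ to be flat by its \emph{excess} $\ee(x,r)$.
This is the least scale invariant Bochner mass of a system of $n$ normalized harmonic functions on the ball.
In section~\ref{sec:excess} we first bound $\ee$ \emph{linearly} by an average of $D_r$.
This refines an argument of Cheeger and Colding \cite{CC96}, in the spirit of the sharp splitting theorem of \cite{CJN}.
We then show that in almost Euclidean regions
\begin{equation}\label{eq:outline}
 \ee(x,s) \leq C_0 \theta^4 \, \ee(x, s/\theta) + C_0 \lambda^{-2} \fint_{B(x,2s)} \ee(\cdot, \lambda s) \, dm ,
\end{equation}
with a constant $C_0$ that does not depend on $\theta$ or $\lambda$.
The first term is Weyl curvature, which is inherited from larger scales.
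The second term is Ricci curvature, which is inherited from smaller scales and scales quadratically.
Since $C_0$ is independent of $\lambda$, any decay rate better than quadratic eventually beats the second term.
In section~\ref{sec:epsreg} we use this to turn the qualitative assumption \eqref{eq:H} into a uniform pointwise decay of $\ee$, and we deduce Theorem~\ref{Thm:epsreg}.
The idea of improving an a priori bound on the size of the singular set by comparing scales is central in \cite{Bam18}, where the induction starts from the smoothness of the flow at small scales.

Sections~\ref{sec:excess} and \ref{sec:epsreg} contain the new arguments.
In section~\ref{sec:codim} we exclude singularities of codimension two by the slicing argument of Cheeger and Naber \cite{CN15}, which Bamler adapted to a class of singular spaces in \cite{Bam17}.
We include the proof, because neither reference is stated for our spaces.
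The main theorems follow in section~\ref{sec:main}.

\section{Terminology and conventions}\label{sec:term}
A \emph{non-collapsed $\RCD(K,n)$ space} is an $\RCD(K,n)$ space whose reference measure is $m = \mathcal{H}^n$, see \cite{DG}.
Its \emph{regular part} $\RR$ is the set of points that have a neighborhood isometric to an open subset of a smooth Ricci flat $n$-manifold.
The complement of $\RR$ is the \emph{singular set}.
For $x \in \RR$, the \emph{curvature radius} $\rrm(x)$ is the supremum of all $r$ such that $B(x,r) \subset \RR$ and $|{\Rm}| \leq r^{-2}$ on $B(x,r)$.
On the singular set we put $\rrm = 0$.
A closed set $S$ has \emph{codimension $>2$} if there is an $\alpha>0$ such that $m(B(S,r) \cap B) = O(r^{2+\alpha})$ for every bounded set $B$.

For a map $u = (u_1, \ldots, u_k)$ we write $G_u$ for the Gram matrix $(\langle \nabla u_i, \nabla u_j \rangle)$, and $I$ denotes the identity matrix.
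Matrices and tensors carry the Hilbert--Schmidt norm.
Integrals are taken with respect to $m$ unless another measure is shown.
Constants $C$ depend only on $n$, unless stated otherwise.
We write $\Psi$ for a quantity that tends to zero with the smallness parameter under discussion, while the other parameters stay fixed.

\section{Preliminaries on $\RCD(0,n)$ spaces}\label{sec:prelim}
We use the following known facts about non-collapsed $\RCD(0,n)$ spaces.

\begin{enumerate}[label=(P\arabic*), leftmargin=*]
\item\label{P:vol} \emph{Volume} \cite{DG,KM}.
The function $D_r(x)$ is non-negative and non-decreasing in $r$.
Pointed spaces with $m(B(p,1)) \geq v>0$ form a compact class, on which $m$ is continuous.
If $D_{2r}(x) \leq \eps$, then $B(x,r)$ is $\Psi r$-close to a Euclidean ball.
The set of points $x$ with $\lim_{r \to 0} D_r(x) \leq \eps(n)$ is contained in an open subset that is a topological $n$-manifold.

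\item\label{P:basic} \emph{First order calculus} \cite{AGS,Raj,Gig15,MN}.
Balls satisfy scale invariant $L^1$ and $L^2$ Poincar\'e inequalities and a Sobolev inequality.
A continuous Sobolev function with $|\nabla f| \leq 1$ is locally $1$-Lipschitz.
There are cutoff functions $\phi$ between concentric balls with scale invariant bounds on $|\nabla \phi|$ and $|\triangle \phi|$.
Distance functions satisfy $|\nabla d| = 1$ almost everywhere and $\triangle d^2 \leq 2n \, m$ as measures.

\item\label{P:grad} \emph{Gradient estimate} \cite{Jia}.
Functions with constant Laplacian are locally Lipschitz.
If $f$ is harmonic on $B(x,r)$ and $\tau<1$, then
\[ \sup_{B(x,\tau r)} |\nabla f| \leq \frac{C(\tau)}{r} \inf_{c \in \IR} \fint_{B(x,r)} |f-c| \leq C(\tau) \fint_{B(x,r)} |\nabla f| . \]
In particular, entire harmonic functions of sublinear growth are constant.

\item\label{P:Boch} \emph{Second order calculus} \cite{Sav,Gig18,Han}.
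The tangent module has dimension $n$, and $\tr \nabla^2 f = \triangle f$.
If $f \in H^{1,2}(X)$ and $\triangle f \in L^2$, then $\| \nabla^2 f \|_{2} \leq \| \triangle f \|_{2}$.
If $\triangle f$ is constant on an open set, then on this set $|\nabla f|^2 \in H^{1,2}_{\rm loc}$, and
\[ \mu_f := \tfrac12 \triangle |\nabla f|^2 \]
is a Radon measure with $\mu_f \geq |\nabla^2 f|^2 m \geq \frac1n (\triangle f)^2 m$.
The usual product and chain rules hold for gradients and Hessians.

\item\label{P:conv} \emph{Convergence} \cite{AH17,AH18}.
Along a convergent sequence of spaces, locally bounded harmonic functions subconverge to a harmonic function, locally uniformly and strongly in $H^{1,2}_{\rm loc}$.
Inner products of their gradients converge strongly in $L^1_{\rm loc}$.
Every harmonic function on the limit arises locally in this way.
A weak $H^{1,2}_{\rm loc}$ limit of functions whose Laplacians tend to zero in total variation is harmonic.

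\item\label{P:split} \emph{Splitting} \cite{ABS}.
If $u : X \to \IR^k$ is harmonic and $G_u \equiv I$, then $X$ is isometric to a product $\IR^k \times X'$, and $u$ is the projection onto the first factor.

\item\label{P:strat} \emph{Quantitative stratification} \cite{CN13,ABS}.
Let $S^k_{\eta,r}$ be the set of points $x$ such that for no $s \in [r,1]$ is $B(x,s)$ $\eta s$-close to the $s$-ball around a vertex of a metric cone that splits off $\IR^{k+1}$.
If $m(B(p,1)) \geq v$, then $m(S^k_{\eta,r} \cap B(p,1)) \leq C(n,v,\eta) r^{n-k-\eta}$.
\end{enumerate}

By \ref{P:Boch}, the map $f \mapsto \mu_f - \frac1n (\triangle f)^2 m$ is a non-negative, measure valued quadratic form on the functions with constant Laplacian.
For a harmonic map $u$ we set $\mu_u := \sum_i \mu_{u_i}$.
The Cauchy--Schwarz inequality for this form gives
\begin{equation}\label{eq:G}
 |\triangle G_u| \leq C \mu_u, \qquad \text{and we also have} \qquad |\nabla G_u| \leq C |\nabla u| \, |\nabla^2 u| .
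\end{equation}

We also need a standard estimate for equations with measure data, which goes back to Stampacchia and to Boccardo and Gallou\"et \cite{BG}.

\begin{Lemma}\label{Lem:measure}
Let $B = B(x,r)$ with $D_{4r}(x) \leq \frac12$.
Let $w \in H^{1,2}_0(B)$, and suppose that $\triangle w$ is a measure on $B$ of total variation $M$.
Then
\[ \int_{\{|w| \leq k\}} |\nabla w|^2 \leq k M \quad \text{for all } k>0, \qquad r^{-1} \| w \|_{1} + \| \nabla w \|_{1} \leq C r M. \]
\end{Lemma}

\begin{proof}
The truncation of $w$ at height $k$ is an $H^{1,2}$-limit of compactly supported Lipschitz functions that are bounded by $k$.
Testing with these gives the first bound.
The Sobolev inequality then gives $m(|w| \geq k) \leq C (M/k)^{n/(n-2)}$.
Hence $m(|\nabla w| > t) \leq kM/t^2 + C (M/k)^{n/(n-2)}$, and optimizing in $k$ yields $m(|\nabla w| > t) \leq C (M/t)^{n/(n-1)}$.
Both $L^1$ bounds follow by integrating these distribution functions.
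\end{proof}

\section{Harmonic charts and their excess}\label{sec:excess}
In this section $X$ is a non-collapsed $\RCD(0,n)$ space with a point $p$ such that
\begin{equation}\label{eq:standing}
 D_{1000}(y) \leq \eps \qquad \text{for all } y \in B(p,1000),
\end{equation}
where $\eps$ is small.
We do not use \eqref{eq:H} yet.
All charts below are taken on balls with center in $B(p,50)$ and radius at most $10$.

\subsection{Definition and first properties}
\begin{Definition}
A \emph{chart} on $B(x,r)$ is a harmonic map $u$ from a neighborhood of $\ov{B}(x,r)$ to $\IR^n$ such that $\fint_{B(x,r)} G_u = I$.
Its \emph{excess} is $r^{2-n} \mu_u (\ov{B}(x,r))$.
We denote by $\ee(x,r)$ the infimum of the excesses of all charts on $B(x,r)$.
\end{Definition}

A chart is not required to be injective.
If $u$ is harmonic and $A = \fint_{B(x,r)} G_u$ is positive definite, then $A^{-1/2} u$ is a chart, which we call the \emph{normalization} of $u$ on $B(x,r)$.
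The function $\ee(\cdot,r)$ is upper semicontinuous, and hence measurable.

\begin{Lemma}\label{Lem:chart}
Let $u$ be a chart on $B(x,r)$ with excess at most $E \leq 1$, and let $G = G_u$.
\begin{enumerate}[label=(\alph*)]
\item We have $|\nabla u| \leq C$ on $B(x,\frac34 r)$, and
\[ \fint_{B(x,r)} |G-I| \leq C \sqrt{E}, \qquad \fint_{B(x,\frac34 r)} |G-I|^2 \leq C E . \]
In particular, the set $Z_u := \{ |G - I| > \frac12 \} \cap B(x,\frac34 r)$ has measure at most $C E r^n$.
\item If $\eps, E \leq \delta$, then $\big| |u(y) - u(z)| - d(y,z) \big| \leq \Psi r$ for all $y,z \in B(x,r/2)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The gradient bound follows from \ref{P:grad}.
By \eqref{eq:G} we have $r \fint_{B(x,r)} |\nabla G| \leq C \sqrt{E}$ and $r^2 \fint_{B(x,3r/4)} |\nabla G|^2 \leq C E$.
So (a) follows from the Poincar\'e inequalities.
For (b), let $\delta \to 0$ along a sequence and use \ref{P:vol} and \ref{P:conv}.
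The limit is a harmonic map on a Euclidean ball with $G \equiv I$, and such a map is an isometry.
\end{proof}

\subsection{Volume controls the excess}
\begin{Lemma}\label{Lem:volume}
If $\eps \leq \eps(n)$, then
\[ \ee(x,r) \leq C \fint_{B(x,2r)} D_{12r} \leq C \eps . \]
\end{Lemma}

\begin{proof}
Rescale so that $r=1$.
Fix $y \in B(x,2)$, let $d = d(y,\cdot)$, and consider the non-negative measure $\sigma := 2n \, m - \triangle d^2$.
Let $\varphi \geq 0$ be a fixed smooth function that equals $1$ on $[0,6]$ and vanishes on $[12,\infty)$.
Then
\begin{align*}
 \sigma(B(y,6)) \leq \int \varphi(d) \, d\sigma &= \int \big( 2n \varphi(d) + 2 d \varphi'(d) \big) \\
 &= - \int_0^{12} \big( 2n \varphi(s) + 2 s \varphi'(s) \big)' \, m(B(y,s)) \, ds .
\end{align*}
The last integral vanishes if $m(B(y,s))$ is replaced by $\omega_n s^n$.
Therefore $\sigma(B(y,6)) \leq C D_{12}(y)$.

Let $b_y$ be the solution of $\triangle b_y = 2n$ on $B(y,6)$ with $w := b_y - d^2 \in H^{1,2}_0(B(y,6))$.
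Then $\triangle w = \sigma$.
Moreover $|w| \leq C$, by the usual $L^\infty$ bound for the Dirichlet problem with bounded data.
So Lemma~\ref{Lem:measure} gives
\begin{equation}\label{eq:w}
 \int_{B(y,6)} \big( |w| + |\nabla w| + |\nabla w|^2 \big) \leq C D_{12}(y).
\end{equation}
Since $|\nabla d^2|^2 = 4 d^2$, we have
\[ \mu_{b_y} - 4n \, m = \tfrac12 \triangle \big( |\nabla b_y|^2 - 4 b_y \big) = \tfrac12 \triangle \big( 2 \langle \nabla d^2, \nabla w \rangle + |\nabla w|^2 - 4 w \big). \]
The left-hand side is non-negative.
We test with a cutoff function that equals $1$ on $B(x,2)$ and is supported in $B(x,3)$.
By \eqref{eq:w},
\begin{equation}\label{eq:b}
 (\mu_{b_y} - 4n \, m)(B(x,2)) \leq C D_{12}(y).
\end{equation}

Fix a Gromov--Hausdorff approximation between $B(x,10)$ and a Euclidean ball, and a small constant $c = c(n)$.
Choose points $y_0, \ldots, y_n$ within distance $c$ of the points that correspond to $0, e_1, \ldots, e_n$, in such a way that $D_{12}(y_i) \leq C \fint_{B(x,2)} D_{12}$.
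The functions $v_i := \frac12 (b_{y_0} - b_{y_i})$ are harmonic on $B(x,4)$.
The measure in \eqref{eq:b} is the value at $b_y$ of the non-negative quadratic form from section~\ref{sec:prelim}.
Hence $\mu_v(B(x,2)) \leq C \fint_{B(x,2)} D_{12}$.

By \eqref{eq:w} and \ref{P:conv}, as $\eps \to 0$ the functions $v_i$ subconverge strongly to the Euclidean functions $\frac12(|z-y_0|^2 - |z-y_i|^2)$, whose gradients are $y_i - y_0$.
So $|\fint_{B(x,1)} G_v - I| \leq \frac12$ if $c$ and $\eps$ are small.
The normalization of $v$ is the desired chart.
\end{proof}

By Lemmas~\ref{Lem:chart}(a) and \ref{Lem:volume}, an almost optimal chart on a ball is almost normalized on smaller balls of comparable size.
Thus, if $\eps$ is small depending on a lower bound for $s/r$, then
\begin{equation}\label{eq:compare}
 \ee(x,s) \leq 2 (r/s)^{n-2} \ee(x,r) \qquad \text{for } s \leq r .
\end{equation}

\subsection{The three scale inequality}
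The next lemma bounds the Bochner measure of a harmonic function by the excess at a small scale $\rho$, together with $L^1$ averages of its Hessian at that scale.
It is essential that these are $L^1$ averages and not $L^2$ averages.

\begin{Lemma}\label{Lem:resolve}
Let $\eps \leq \eps(n)$ and $0 < \rho \leq s$.
Let $f$ be harmonic on $B(x,4s)$, with $|\nabla f| \leq \Lambda$ and $|\nabla^2 f| \leq a + g$ for a constant $a \geq 0$ and a function $g \geq 0$.
Then
\[ \mu_f(\ov{B}(x,s)) \leq C \bigg( \frac{\Lambda^2}{\rho^2} \int_{B(x,2s)} \ee(\cdot,\rho) + a^2 s^n + \frac1{\rho^n} \Big( \int_{B(x,4s)} g \Big)^2 \bigg). \]
\end{Lemma}

\begin{proof}
We first show that for $y \in B(x,2s)$
\begin{equation}\label{eq:local}
 \mu_f(B(y,\rho/4)) \leq C \Lambda^2 \rho^{n-2} \ee(y,\rho) + C \rho^n \Big( \fint_{B(y,\rho)} |\nabla^2 f| \Big)^2 .
\end{equation}
Rescale so that $\rho = 1$.
Let $v$ be a chart on $B(y,1)$ with excess $E \leq 1$, and put $B' := B(y,\frac34)$.
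Consider the vector valued function $c := (\langle \nabla f, \nabla v_i \rangle)_i$ and its mean $\ov{c}$ over $B'$.
On $B'$ we have $|c| \leq C \Lambda$ and $|\nabla c| \leq C ( |\nabla^2 f| + \Lambda |\nabla^2 v| )$.
So
\[ \int_{B'} |c - \ov{c}| \leq C N, \qquad \text{where} \quad N := \int_{B(y,1)} |\nabla^2 f| + \Lambda \sqrt{E}. \]
The function $w := f - \ov{c} \cdot v$ is harmonic, and
\[ (\langle \nabla w, \nabla v_i \rangle)_i = (c - \ov{c}) - (G_v - I) \ov{c} . \]
The tangent module has dimension $n$.
So outside $Z_v$ the vectors $\nabla v_i$ form a uniformly non-degenerate basis, and there $|\nabla w| \leq C ( |c - \ov{c}| + \Lambda |G_v - I| )$.
On $Z_v$ we use $|\nabla w| \leq C \Lambda$ and $m(Z_v) \leq C E$.
Altogether $\int_{B'} |\nabla w| \leq C N$.

By \ref{P:grad} we get $|\nabla w| \leq C N$ on $B(y,\frac12)$.
Testing $\mu_w = \frac12 \triangle |\nabla w|^2$ with a cutoff function gives $\mu_w(B(y,\frac14)) \leq C N^2$.
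Now \eqref{eq:local} follows from $\mu_f \leq 2 \mu_w + 2 \mu_{\ov{c} \cdot v}$, after taking the infimum over $v$.

Let $\{ z_j \}$ be a maximal $\rho/8$-separated subset of $\ov{B}(x,s)$.
Choose $y_j \in B(z_j,\rho/8)$ such that $\ee(y_j,\rho) \leq \fint_{B(z_j,\rho/8)} \ee(\cdot,\rho)$.
The balls $B(y_j,\rho/4)$ cover $\ov{B}(x,s)$.
The balls $B(y_j,\rho)$ lie in $B(x,4s)$ and have bounded overlap.
Summing \eqref{eq:local} over $j$ proves the lemma.
\end{proof}

\begin{Proposition}\label{Prop:three}
There is a constant $C_0 = C_0(n)$ such that for all $\theta \in (0,\frac1{40}]$ and $\lambda \in (0,1]$ there is a $\delta>0$ with the following property.
Assume that $\eps \leq \delta$, and let $u$ be a chart on $B(x,r)$ with excess at most $E \leq \delta$.
Put
\[ s := \theta r, \qquad \mathcal{A} := \lambda^{-2} \fint_{B(x,2s)} \ee(\cdot, \lambda s). \]
Then:
\begin{enumerate}[label=(\alph*)]
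\item The normalization of $u$ on $B(x,s)$ has excess at most $C_0 (\theta^2 E + \mathcal{A})$.
\item $\ee(x,s) \leq C_0 (\theta^4 E + \mathcal{A})$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We may assume that $r=1$, $u(x)=0$ and $E>0$.
Write $B_t = B(x,t)$, $G = G_u$ and $Z = Z_u$.
The constants $C$ do not depend on $\theta$ or $\lambda$, and $\Psi \to 0$ as $\delta \to 0$ for fixed $\theta$.
We call a function \emph{negligible} if its $L^1(B_{4\theta})$-norm is at most $\Psi \sqrt{E}$.
By Lemma~\ref{Lem:chart}(a) and the Cauchy--Schwarz inequality, the functions
\begin{equation}\label{eq:negl}
 |G-I| \, |\nabla^2 u|, \qquad \sqrt{E} \, |G-I|, \qquad \big( |\nabla^2 u| + \sqrt{E} \big) \chi_Z
\end{equation}
have $L^1(B_{3/4})$-norm at most $CE$.
So they are negligible.

\emph{Step 1: Decomposition of the Gram matrix.}
On $B_{1/2}$ write $G = H + W$, where $H$ is harmonic and $W \in H^{1,2}_0(B_{1/2})$.
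By \eqref{eq:G} and Lemma~\ref{Lem:measure} we have $\| \nabla W \|_1 \leq C E$, so $|\nabla W|$ is negligible.
It follows that $\| \nabla H \|_1 \leq C \sqrt{E}$, and hence $|\nabla H| \leq C \sqrt{E}$ on $B_{1/4}$.

Set $\Gamma_{k,ij} := \nabla^2 u_k (\nabla u_i, \nabla u_j)$.
The product rule gives
\begin{equation}\label{eq:Koszul}
 2 \Gamma_{k,ij} = \langle \nabla u_i, \nabla G_{jk} \rangle + \langle \nabla u_j, \nabla G_{ik} \rangle - \langle \nabla u_k, \nabla G_{ij} \rangle .
\end{equation}
Outside $Z$ we have $|\nabla^2 u| \leq C |\Gamma|$.
Together with \eqref{eq:negl} this shows that on $B_{4\theta}$
\[ |\nabla^2 u| \leq C \sqrt{E} + (\text{negligible}). \]
Lemma~\ref{Lem:resolve}, with $\rho = \lambda \theta$, now gives
\[ \theta^{2-n} \mu_u(\ov{B}_\theta) \leq C \mathcal{A} + C \theta^2 E + C \theta^{2-n} (\lambda \theta)^{-n} \Psi^2 E . \]
For small $\delta$ the last term is at most $\theta^2 E$, and the mean of $G$ over $B_\theta$ is close to $I$.
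This proves (a).

\emph{Step 2: The Hessian is almost constant.}
We claim that there are constants $h_{l,ij}$, symmetric in $i,j$ and of size at most $C \sqrt{E}$, such that on $B_{4\theta}$
\[ \big| \langle \nabla u_l, \nabla H_{ij} \rangle - h_{l,ij} \big| \leq C \theta \sqrt{E} + (\text{negligible}). \]
To see this, consider any sequence of such configurations with $\delta \to 0$.
By \ref{P:conv}, after passing to a subsequence, $u$ converges to orthonormal coordinates on a Euclidean ball.
Also $(H - H(x))/\sqrt{E}$ converges on $B_{1/4}$ to a harmonic function $H^\infty$ with $|\nabla H^\infty| \leq C$.
So $\langle \nabla u_l, \nabla H_{ij} \rangle / \sqrt{E}$ converges strongly in $L^1(B_{4\theta})$ to $\partial_l H^\infty_{ij}$.
On $B_{4\theta}$ this limit differs from its value at the origin by at most $C \theta$.
The claim follows.

By \eqref{eq:Koszul} there are therefore constants $c_{k,ij}$, symmetric in $i,j$ and of size at most $C\sqrt{E}$, such that on $B_{4\theta}$
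\begin{equation}\label{eq:const}
 |\Gamma_{k,ij} - c_{k,ij}| \leq C \theta \sqrt{E} + (\text{negligible}).
\end{equation}
Outside $Z$ we have $\sum_{i,j} (G^{-1})_{ij} \Gamma_{k,ij} = \tr \nabla^2 u_k = 0$.
So $\sum_i \Gamma_{k,ii}$ is negligible, by \eqref{eq:negl}.
Averaging \eqref{eq:const} over $B_{4\theta}$ gives $|\sum_i c_{k,ii}| \leq C \theta \sqrt{E}$ for small $\delta$.
We may thus replace $c_{k,ij}$ by its trace free part in $i,j$, without affecting \eqref{eq:const}.

\emph{Step 3: A better chart.}
Put $q_k := \frac12 \sum_{i,j} c_{k,ij} u_i u_j$.
Since $c_{k,ij}$ is trace free,
\[ \triangle q_k = \sum_{i,j} c_{k,ij} (G_{ij} - \delta_{ij}), \]
which has $L^2(B_{1/2})$-norm at most $C E$.
Let $w_k \in H^{1,2}_0(B_{1/2})$ be the solution of $\triangle w_k = \triangle q_k$.
Then $\| w \|_{H^{1,2}} \leq C E$.
Applying \ref{P:Boch} to the product of $w$ with a cutoff function, we get $\| \nabla^2 w \|_{L^2(B_{1/4})} \leq C E$.

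The map $u' := u - q + w$ is harmonic on $B_{1/2}$.
By \ref{P:grad} we have $|\nabla (u' - u)| \leq C \sqrt{E}$ on $B_{1/4}$.
Moreover,
\[ \nabla^2 u'_k = \Big( \nabla^2 u_k - \sum_{i,j} c_{k,ij} \, du_i \otimes du_j \Big) - \sum_{i,j} c_{k,ij} \, u_i \nabla^2 u_j + \nabla^2 w_k . \]
The last two terms have $L^2(B_{1/4})$-norm at most $CE$, so they are negligible.
On $Z$ the term in parentheses is negligible, by \eqref{eq:negl}.
Outside $Z$ we evaluate it on the basis $\nabla u_i$, and find that it is bounded by $C |\Gamma - c| + C \sqrt{E} |G-I|$.
So by \eqref{eq:const}, on $B_{4\theta}$,
\[ |\nabla^2 u'| \leq C \theta \sqrt{E} + (\text{negligible}). \]
As in Step 1, Lemma~\ref{Lem:resolve} now gives $\theta^{2-n} \mu_{u'}(\ov{B}_\theta) \leq C \mathcal{A} + C \theta^4 E$ for small $\delta$.
The mean of $G_{u'}$ over $B_\theta$ is close to $I$, so (b) follows by normalizing $u'$.
\end{proof}

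Applying (b) to almost optimal charts, we obtain \eqref{eq:outline} whenever $\eps$ is small depending on $\theta$ and $\lambda$.

\section{$\eps$-regularity Theorem}\label{sec:epsreg}
In this section we assume \eqref{eq:standing} and, for some $\alpha \in (0,1]$ and $A<\infty$,
\begin{equation}\label{eq:apriori}
 \int_{B(p,100)} D_r \leq A r^{2+\alpha} \qquad \text{for all } r > 0 .
\end{equation}
Constants, including the required smallness of $\eps$, may now depend on $n$ and $\alpha$.
They never depend on $A$.

\subsection{Decay of the excess}
We first make the a priori bound \eqref{eq:apriori} uniform.

\begin{Lemma}\label{Lem:meandecay}
There are constants $L \geq 40$ and $C$ such that the following holds if $\eps$ is small.
For all $x \in B(p,10)$, $t \in (0,1]$ and integers $j \geq 0$,
\[ \fint_{B(x,t)} \ee(\cdot, L^{-j} t) \leq C L^{-(2+\alpha) j} \, \ee(x,8t). \]
\end{Lemma}

\begin{proof}
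Rescale so that $t=1$; this changes the value of $A$.
Let $u$ be a chart on $B(x,8)$ with excess $E \leq 1$.
For $y \in B(x,2)$ and $\rho \leq 1$ we have
\[ \ee(y,\rho) \leq C \rho^{2-n} \mu_u(\ov{B}(y,\rho)) + C \fint_{B(y,\rho)} |G_u - I|^2 . \]
Indeed, if the last mean is at most $\frac14$, then we can normalize $u$ on $B(y,\rho)$ by a bounded matrix.
Otherwise the bound follows from $\ee \leq 1$.
Integrating in $y$ and using Lemma~\ref{Lem:chart}(a), we get the crude estimate
\begin{equation}\label{eq:crude}
 \int_{B(x,2)} \ee(\cdot,\rho) \leq C E \qquad \text{for all } \rho \leq 1 .
\end{equation}

For $j \geq 0$ and $R \in [1,2)$ define
\[ m_j(R) := L^{2j} \int_{B(x,R)} \ee(\cdot, L^{-j}), \qquad Q := \sup_{j,R} \; (2-R)^3 L^{\alpha j} m_j(R). \]
By Lemma~\ref{Lem:volume} and \eqref{eq:apriori} we have $Q < \infty$.
This is the only use of \eqref{eq:apriori}.

If $j=0$ or $2-R < 4 L^{-j}$, then \eqref{eq:crude} and $\alpha \leq 1$ give
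\[ (2-R)^3 L^{\alpha j} m_j(R) \leq C L^{(\alpha-1)j} E \leq C E. \]
In the remaining case put $R' := R + 2L^{-j}$, so that $2-R' \geq \frac12 (2-R)$.
We integrate \eqref{eq:outline}, with $s = L^{-j}$ and $\theta = \lambda = L^{-1}$, over $B(x,R)$.
The volumes of balls of equal radius differ by a factor of at most $2$, so Fubini's theorem gives
\[ m_j(R) \leq C_0 L^{-2} m_{j-1}(R) + 2 C_0 \, m_{j+1}(R'). \]
The two cases together show that
\[ Q \leq C E + \big( C_0 L^{\alpha-2} + 16 C_0 L^{-\alpha} \big) Q . \]
Choose $L$ so large that the term in parentheses is at most $\frac12$.
Then choose $\eps$ so small that \eqref{eq:outline} holds for this $L$.
We obtain $Q \leq 2CE$, and the lemma follows by taking $R=1$ and the infimum over $u$.
\end{proof}

\begin{Proposition}\label{Prop:decay}
If $\eps$ is small, then $\ee(x,r) \leq C \eps r^3$ for all $x \in B(p,10)$ and $r \in (0,1]$.
\end{Proposition}

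\begin{proof}
Fix $\theta \leq \frac1{40}$ such that $C_0 \theta^4 \leq \frac12 \theta^3$.
Let $J \geq 1$ be an integer, and put $\lambda := 2 L^{-J}$ and $s := \theta r$.
We apply Lemma~\ref{Lem:meandecay} with $t = 2s$, and then \eqref{eq:compare}:
\[ \lambda^{-2} \fint_{B(x,2s)} \ee(\cdot, \lambda s) \leq C L^{-\alpha J} \ee(x,16 s) \leq C L^{-\alpha J} \theta^{2-n} \ee(x,r). \]
Fix $J$ so large that the right-hand side is at most $\theta^3 \ee(x,r) / 2C_0$.
Then choose $\eps$ so small that \eqref{eq:outline} holds for these $\theta$ and $\lambda$.
We get $\ee(x,\theta r) \leq \theta^3 \ee(x,r)$.
The proposition follows by iteration, using Lemma~\ref{Lem:volume} at $r=1$ and \eqref{eq:compare} at the intermediate radii.
\end{proof}

\subsection{Proof of the regularity theorem}
\begin{proof}[Proof of Theorem~\ref{Thm:epsreg}]
We may assume that $\alpha \leq 1$.
If $d(p,y) \leq \tau r_0$, then
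\[ 1 - D_{r_0}(y) \geq (1-\tau)^n (1 - D_{r_0}(p)). \]
So, after rescaling by a large factor and renaming $\eps$, we may assume \eqref{eq:standing} and \eqref{eq:apriori}.
It suffices to show that a ball of definite size around $p$ is smooth and Ricci flat, with curvature bounded in terms of $n$ and $\alpha$.

\emph{Step 1: One chart works at all scales.}
Let $u$ be a chart on $B(p,2)$ with excess at most $C \eps$, and write $G = G_u$.
Fix $\theta \leq \frac1{40}$ such that $C_0 \theta^2 \leq \frac12 \theta^{3/2}$.
For $x \in B(p,1)$ let $A_k := \fint_{B(x,\theta^k)} G$, and let $E_k$ be the excess of the normalization of $u$ on $B(x,\theta^k)$.
Then $|A_0 - I| \leq C \sqrt\eps$ and $E_0 \leq C \eps$.

As long as $E_k$ is small, Proposition~\ref{Prop:three}(a) with $\lambda = 1$, Proposition~\ref{Prop:decay} and Lemma~\ref{Lem:chart}(a) give
\[ E_{k+1} \leq \tfrac12 \theta^{3/2} E_k + C \eps \theta^{3k}, \qquad \big| A_k^{-1/2} A_{k+1} A_k^{-1/2} - I \big| \leq C \sqrt{E_k}. \]
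By induction, $E_k \leq C \eps \theta^{3k/2}$ and $|A_k - I| \leq C \sqrt\eps$ for all $k$.
Hence
\begin{equation}\label{eq:Morrey}
 \mu_u(B(x,s)) \leq C \eps s^{n-1/2} \qquad \text{for all } x \in B(p,1), \ s \leq 1 .
\end{equation}
By the Poincar\'e inequality and Campanato's criterion, $G$ has a $C^{3/4}$ representative on $B(p,\frac12)$, and $|G-I| \leq C \sqrt\eps$ there.

\emph{Step 2: The distance is Riemannian.}
Let $U := B(p,\frac14)$ and let $y,z \in U$ be distinct.
Apply Lemma~\ref{Lem:chart}(b) to the normalization of $u$ on $B(y,\theta^k)$, where $\frac12 \theta^{k+1} \leq d(y,z) < \frac12 \theta^k$.
This shows that $u$ is bi-Lipschitz on $U$.
By \ref{P:vol} and invariance of domain, $u(U)$ is open in $\IR^n$.
We identify $U$ with $u(U)$.
The measure $m = \mathcal{H}^n$ is then comparable to Lebesgue measure.

For $f \in C^1(U)$ the chain rule gives $|\nabla f|^2 = \sum G_{ij} \partial_i f \partial_j f$.
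By mollification, the same formula holds for Lipschitz $f$.
Let $g$ be the continuous Riemannian metric with $g^{ij} = G_{ij}$.
By \ref{P:basic}, the locally $1$-Lipschitz functions for $d$ and for $g$ are the same.
So $d$ agrees locally with the distance of $g$.
Consequently $m$ is the volume measure of $g$, the operator $\triangle$ is its Laplace--Beltrami operator, and the $u_i$ are harmonic coordinates.

\emph{Step 3: The metric is $W^{2,q}$.}
By \eqref{eq:G} and \eqref{eq:Morrey}, the entries of $G$ solve a linear divergence form equation with $C^{3/4}$ coefficients.
The right-hand side is a measure with growth $s^{n-1/2}$ on $s$-balls.
Since $n - \frac12 > n-1$, it follows that $G \in C^{1,\gamma}_{\rm loc}(U)$ for some $\gamma>0$, with uniform bounds (see \cite{Lie}).
By \eqref{eq:Koszul}, $\nabla^2 u$ is then locally bounded.

Now apply Lemma~\ref{Lem:resolve} to the components of $u$, with no integrable error term, and let $\rho \to 0$.
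The first term in that lemma tends to zero by Proposition~\ref{Prop:decay}.
So locally $\mu_u(B(x,s)) \leq C s^n$.
Hence $\triangle G \in L^\infty_{\rm loc}$, and $g \in W^{2,q}_{\rm loc}$ for all $q<\infty$, again with uniform bounds.

\emph{Step 4: The metric is Ricci flat.}
The Ricci tensor of $g$ now lies in $L^q_{\rm loc}$, and every harmonic function $f$ satisfies Bochner's formula
\[ \mu_f = \big( |\nabla^2 f|^2 + \Ric(\nabla f, \nabla f) \big) m. \]
Taking for $f$ the linear combinations of the $u_i$ and using \ref{P:Boch}, we find that $\Ric \geq 0$ almost everywhere.

Let $x$ be a Lebesgue point of the scalar curvature $R$, and suppose that $R(x) > 0$.
By Proposition~\ref{Prop:decay} there are charts $v$ on $B(x,r)$ with $\mu_v(B(x,r)) \leq C r^{n+1}$.
For small $r$, Lemma~\ref{Lem:chart}(a) shows that the bounds $G_v \geq \frac12 I$ and $R \geq \frac12 R(x)$ hold simultaneously on at least half of $B(x,r/2)$.
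So $\mu_v(B(x,r)) \geq c R(x) r^n$ with $c=c(n)>0$, which is impossible as $r \to 0$.

Thus $\Ric = 0$ almost everywhere.
In harmonic coordinates this is an elliptic system of the form $g^{kl} \partial_k \partial_l g_{ij} = Q_{ij}(g,\partial g)$.
Schauder theory now shows that $g$ is smooth, with uniform interior bounds on all derivatives.
\end{proof}

\section{The size of the singular set}\label{sec:codim}
\subsection{Statement of the results}
For $\eps>0$, let $\CC(\eps)$ be the class of non-collapsed $\RCD(0,n)$ spaces with the following two properties:
\begin{enumerate}[label=(\arabic*)]
\item The singular set has codimension $>2$.
\item If $D_r(x) \leq \eps$, then $\rrm(x) \geq \eps r$.
\end{enumerate}
Let $\ov\CC(\eps)$ be the class of non-collapsed pointed limits of such spaces.
It is closed under rescaling and under non-collapsed limits.
By volume convergence and the Cheeger--Gromov compactness theorem for Einstein metrics, its members satisfy (2) with $\eps/2$ in place of $\eps$.
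For the same reason, every convergent sequence in this class converges smoothly on the regular part of its limit.

\begin{Proposition}\label{Prop:nocodim2}
If a metric cone in $\ov\CC(\eps)$ splits off $\IR^{n-2}$, then it is isometric to $\IR^n$.
\end{Proposition}

\begin{Proposition}\label{Prop:size}
Let $X \in \ov\CC(\eps)$ and $m(B(p,1)) \geq v$.
Then for all $s,\eta \in (0,1)$
\[ m \big( \{ \rrm < s \} \cap B(p,1) \big) \leq C(n,\eps,v,\eta) s^{3-\eta}. \]
If $X \in \CC(\eps)$ and its regular part is orientable, then $3$ can be replaced by $4$.
\end{Proposition}

The proofs in this section follow \cite{CN15}.

\subsection{Splitting maps}
Let $X \in \CC(\eps)$, and let $u = (u_1, \ldots, u_k)$ be harmonic on an open set, with $|\nabla u| \leq \Lambda$.
Set $\omega^\ell := du_1 \wedge \ldots \wedge du_\ell$ for $\ell \leq k$.
On $\RR$ the forms $du_a$ have vanishing rough Laplacian, because $\Ric=0$.
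So the product rule and Kato's inequality give, in the sense of distributions on $\RR$,
\begin{equation}\label{eq:Kato}
 |\nabla |\omega^\ell|| \leq C(\Lambda) |\nabla^2 u|, \qquad \triangle |\omega^\ell| \geq - C(\Lambda) |\nabla^2 u|^2 .
\end{equation}
The singular set has codimension $>2$.
So there are Lipschitz cutoff functions $\chi_j \nearrow \chi_\RR$ that vanish near it and satisfy $\nabla \chi_j \to 0$ in $L^2_{\rm loc}$.
Since $|\omega^\ell|$ is bounded and $\nabla^2 u \in L^2_{\rm loc}$, inserting these cutoff functions shows that $|\omega^\ell| \in H^{1,2}_{\rm loc}$ and that \eqref{eq:Kato} holds across the singular set.
In particular, $\triangle |\omega^\ell|$ is a Radon measure.

Fix a point $x$.
If $\fint_{B(x,s)} G_u$ is positive definite, let $T_s$ be the lower triangular matrix with positive diagonal for which $\fint_{B(x,s)} G_{T_s u} = I$.
Put
\[ \zeta(s) := \fint_{B(x,s)} |G_{T_s u} - I| . \]
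Suppose that $\zeta \leq \eta \leq \eta(n)$ on $[s,1]$.
By volume doubling, $|T_t T_{2t}^{-1} - I| \leq C \eta$ for $t \in [s,\frac12]$.
Together with \ref{P:grad} this gives
\begin{equation}\label{eq:growth}
 \sup_{B(x,Rs)} |\nabla (T_s u)| \leq C R^{C \eta} \qquad \text{for } 1 \leq R \leq \frac{1}{4s}.
\end{equation}

\begin{Lemma}\label{Lem:transform}
For all $\eta, v>0$ there is a $\delta>0$ with the following property.
Let $X \in \CC(\eps)$ and $m(B(x,1)) \geq v$, and let $u : B(x,2) \to \IR^k$, $k \leq n$, be harmonic with $\fint_{B(x,1)} |G_u - I| \leq \delta$.
Assume that for some $r \in (0,1)$, all $s \in [r,1]$ and all $\ell \leq k$
\begin{equation}\label{eq:good}
 s^2 \, \big| \triangle |\omega^\ell| \big| (B(x,s)) \leq \delta \int_{B(x,s)} |\omega^\ell| .
\end{equation}
Then $T_s$ exists and $\zeta(s) \leq \eta$ for all $s \in [r,1]$.
\end{Lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being empty.
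We may assume that $\eta$ is small.
If the lemma fails, then there is a sequence of counterexamples with $\delta_i \to 0$.
By continuity there are largest scales $s_i \in [r_i,1]$ with $\zeta(s_i) = \eta$, and $s_i \to 0$.
Rescale by $s_i^{-1}$.
By \eqref{eq:growth} and \ref{P:conv}, the rescaled maps $T_{s_i}(u_i - u_i(x_i))$ subconverge to an entire harmonic map $w$ on a non-collapsed $\RCD(0,n)$ space.
It satisfies $|\nabla w| \leq C R^{C\eta}$ on $B(x_\infty,R)$ for $R \geq 1$, and
\[ \fint_{B(x_\infty,1)} G_w = I, \qquad \fint_{B(x_\infty,1)} |G_w - I| = \eta . \]

Because the matrices $T_s$ are lower triangular, the induction hypothesis applies to the first $k-1$ components, at each of the scales $R s_i$.
So the Gram matrix of $w_1, \ldots, w_{k-1}$ is constant on every ball, and hence it is the identity.
In particular $\mu_{w_a} = 0$ for $a<k$.
By the Cauchy--Schwarz inequality for the form $\mu$, the function $\langle \nabla w_a, \nabla w_k \rangle$ is therefore harmonic.
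It has sublinear growth, so it is constant, and by the normalization it vanishes.
Thus $|dw_1 \wedge \ldots \wedge dw_k| = |\nabla w_k|$.

The condition \eqref{eq:good} is invariant under lower triangular transformations of $u$.
Along the rescaled sequence, the functions $|\omega^k|$ are locally bounded in $H^{1,2}$, by \eqref{eq:Kato} and \ref{P:Boch}.
Their Laplacians tend to zero locally in total variation, by \eqref{eq:good}.
So their limit $|\nabla w_k|$ is harmonic.
It has sublinear growth, and hence it is constant.
We conclude that $G_w \equiv I$, which is a contradiction.
\end{proof}

\subsection{Proofs of the propositions}
\begin{proof}[Proof of Proposition~\ref{Prop:nocodim2}]
Let $k = n-2$.
Suppose that spaces $(X_i,p_i)$ in $\CC(\eps)$ converge to a cone $\IR^k \times \Sigma \neq \IR^n$, based at a vertex.
The factor $\Sigma$ is a cone over a circle or an interval \cite{Ket,KL}.
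So it has smooth, flat points arbitrarily close to its vertex.
By volume comparison, all balls of radius $r \leq 1$ near $p_i$ have volume at least $v r^n$, for some $v>0$.
Constants in this proof may depend on $v$.

By \ref{P:conv} there are harmonic maps $u_i : B(p_i,10) \to \IR^k$ that converge to the projection onto $\IR^k$.
On $B(p_i,8)$ their gradients are uniformly bounded, and $G_{u_i} \to I$ in $L^1$.
Testing $\mu_{u_i} = \frac12 \triangle (\tr G_{u_i} - k)$ with a cutoff function shows that $\nabla^2 u_i \to 0$ in $L^2(B(p_i,6))$.
Next we test $\triangle(|\omega_i^\ell| - 1)$ with a cutoff function and use the one-sided bound \eqref{eq:Kato}.
This gives
\[ \kappa_i := \sum_{\ell \leq k} \big| \triangle |\omega_i^\ell| \big| (B(p_i,4)) \longrightarrow 0 . \]
Choose $\delta_i \to 0$ so slowly that $\kappa_i / \delta_i \to 0$ and $\fint_{B(x,1)} |G_{u_i} - I| \leq \delta_i$ for all $x \in B(p_i,2)$.

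\emph{Step 1: Choice of a level set.}
Call $x \in B(p_i,2)$ \emph{bad} if \eqref{eq:good}, with $\delta = \delta_i$, fails for some $s \in (0,1]$ and some $\ell$.
For a bad point $x$, choose such a radius $s_x$ that exceeds half of the supremum of all such radii.
For large $i$ we have $s_x \leq \frac1{100}$, because $\kappa_i/\delta_i \to 0$.
Lemma~\ref{Lem:transform} then applies down to the scale $10 s_x$.
With $T := T_{10 s_x}$ we get, for large $i$,
\[ |\nabla (T u_i)| \leq C \ \text{ on } B(x,5s_x), \qquad \det T \fint_{B(x,s_x)} |\omega_i^k| \geq \tfrac12 . \]
We also have $|\omega_i^k| \leq C |\omega_i^\ell|$.
So the Lebesgue measure of $u_i(B(x,5s_x))$ is at most
\[ \frac{C s_x^{n-2}}{\det T} \leq C s_x^{-2} \int_{B(x,s_x)} |\omega_i^\ell| \leq \frac{C}{\delta_i} \big| \triangle |\omega_i^\ell| \big| (B(x,s_x)). \]
By Vitali's covering lemma, the image of the set of bad points has outer measure at most $C \kappa_i/\delta_i \to 0$.

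The singular set of $X_i$ has vanishing $(n-2)$-dimensional Hausdorff measure, and $u_i$ is Lipschitz.
So the image of the singular set is a null set.
We can therefore choose values $y_i \to 0$ such that
\[ F_i := u_i^{-1}(y_i) \cap B(p_i,2) \]
contains no bad points and no singular points.

\emph{Step 2: Blow-up along the level set.}
Let $z \in \Sigma$ be a smooth point close to the vertex.
Near $(0,z)$ the spaces $X_i$ and the maps $u_i$ converge smoothly.
By the implicit function theorem there are points of $F_i$ that converge to $(0,z)$.
The vertex is not a smooth point, so the curvature radii at these points are eventually at most $3|z|$.
Since $|z|$ can be taken arbitrarily small, the minimum of the function
\[ \frac{\rrm(x)}{1 - d(p_i,x)}, \qquad x \in F_i \cap B(p_i,1), \]
tends to zero.
This minimum is positive, because $F_i \subset \RR$.
Let it be attained at $x_i$, and put $r_i := \rrm(x_i)$.

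Rescale by $r_i^{-1}$, and pass to a limit $(Y,x_\infty)$.
It has Euclidean volume growth.
Since $x_i$ is not bad, Lemma~\ref{Lem:transform} shows that $\zeta \to 0$ at $x_i$, uniformly over all scales.
By \eqref{eq:growth}, the rescaled maps $T_{r_i}(u_i - y_i)$ subconverge to a harmonic map $w$ with $G_w \equiv I$.
So $Y = \IR^k \times \Sigma'$ by \ref{P:split}, with $\Sigma'$ connected.

Let $F \subset \{0\} \times \Sigma'$ be the set of limit points of the sets $F_i$.
It is closed and contains $x_\infty$.
By the choice of $x_i$, the rescaled curvature radius is at least $\frac12$ on $F_i$, at any bounded distance from $x_i$ and for large $i$.
So the convergence is smooth near each point of $F$.
As $dw$ has full rank, the implicit function theorem shows that $F$ is also open in $\{0\} \times \Sigma'$.

Hence $\Sigma'$ is a smooth, complete and flat surface.
It has quadratic area growth, so $Y = \IR^n$.
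But then volume convergence and property (2) imply that $\rrm(x_i)/r_i \to \infty$, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:size}]
We claim that there is an $\eta_0 = \eta_0(n,\eps,v)>0$ with the following property.
If $x \in B(p,1)$, $s \leq 1$, and $B(x,s)$ is $\eta_0 s$-close to the ball around a vertex of a cone that splits off $\IR^{n-2}$, then $\rrm(x) \geq \eta_0 s$.

Otherwise, we rescale a sequence of counterexamples by $s_i^{-1}$ and pass to a limit in $\ov\CC(\eps)$.
Its tangent cone at the base point splits off $\IR^{n-2}$.
So this tangent cone is $\IR^n$, by Proposition~\ref{Prop:nocodim2}.
By volume convergence and property (2), the ratios $\rrm(x_i)/s_i$ are then bounded from below, which is a contradiction.

The claim shows that $\{ \rrm < \eta_0 r \} \cap B(p,1) \subset S^{n-3}_{\eta,r}$ for all $\eta \leq \eta_0$.
So the first assertion follows from \ref{P:strat}.

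For the second assertion, consider a cone $\IR^{n-3} \times C(N)$ that is a non-collapsed limit of spaces in $\CC(\eps)$ with orientable regular parts.
Away from $\IR^{n-3} \times \{ \text{vertex} \}$, its tangent cones split off $\IR^{n-2}$.
So it is smooth and Ricci flat there, and $N$ is a closed surface of curvature $1$.
If $N$ were $\IR P^2$, then smooth convergence would produce orientation reversing loops in the regular parts of the approximating spaces.
Hence the cone is $\IR^n$.
The argument above now applies with $n-3$ in place of $n-2$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}
We use the following elementary estimate.
If $y \in \RR$ and $m(B(y,r)) \geq v r^n$ for all $r \leq 1$, then
\begin{equation}\label{eq:smoothD}
 D_r(y) \leq C(n,v) \Big( \frac{r}{\min \{ \rrm(y), 1 \}} \Big)^4 \qquad \text{for all } r>0 .
\end{equation}
To see this, let $r_1$ denote the minimum in the denominator.
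The injectivity radius at $y$ is at least $c(n,v) r_1$, and we may assume that $r$ is smaller than this bound.
In polar coordinates around $y$, the shape operator of the distance spheres is $t^{-1} I + O(t/r_1^2)$.
Since $\Ric = 0$, the traced Riccati equation then shows that the mean curvature is $(n-1)/t + O(t^3/r_1^4)$.
Integration gives \eqref{eq:smoothD}.

\begin{proof}[Proof of Theorem~\ref{Thm:structure}]
We first show that each of (i) and (ii) implies that $X \in \CC(\eps)$, for some $\eps$ that depends on $n$ and on the exponent $\alpha$ in the hypothesis.
We may assume that $\alpha \leq 1$.

Assume (i).
Property (2) is Theorem~\ref{Thm:epsreg}.
It implies that every singular point $x$ satisfies $D_r(x) > \eps$ for all $r$.
So there is a $c = c(n,\eps)>0$ such that $D_r \geq \eps/2$ on the $cr$-neighborhood of the singular set.
By \eqref{eq:H}, the singular set has codimension $>2$.

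Assume (ii), and let $S_0$ be the closed set in question.
Then property (1) is clear.
Suppose that $D_{r_0}(p)$ is small.
On a ball $B = B(p,cr_0)$ of definite size, $D_r$ is then small for all $r \leq r_0$.
Anderson's $\eps$-regularity theorem for smooth balls \cite{And} gives $\rrm \geq c \min \{ d(\cdot,S_0), r_0 \}$ on $B$.
We integrate \eqref{eq:smoothD} and the bound $D_r \leq 1$ over dyadic neighborhoods of $S_0$.
This shows that \eqref{eq:H} holds on $B$.
So Theorem~\ref{Thm:epsreg}, applied to $B$, yields property (2).

In both cases Proposition~\ref{Prop:size} now applies.
It implies (ii).
Combined with \eqref{eq:smoothD}, it also implies \eqref{eq:H} with $\alpha = \frac12$.
So (i) and (ii) are equivalent, and we may take $\alpha = \frac12$ in the first part of this proof.
Thus $X \in \CC(\eps(n))$, which is assertion (a).
Assertions (b) and (c) follow from Proposition~\ref{Prop:size} by rescaling.
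\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:compact}]
By the previous proof, $X_i \in \CC(\eps(n))$.
By \ref{P:vol} a subsequence converges to a space $X \in \ov\CC(\eps(n))$, and the convergence is smooth on its regular part.
Proposition~\ref{Prop:size} shows that the singular set of $X$ has codimension $>2$.
So $X$ is weakly Ricci flat, by Theorem~\ref{Thm:structure}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Einstein}]
We may assume that $\alpha \leq 1$.
The cone $C(X)$ is a non-collapsed $\RCD(0,n+1)$ space, with measure $t^n \, dt \, dm$ \cite{Ket,DG}.
If $t \geq 2r$, then the $r$-ball around $(t,x)$ meets each level of the cone in a ball around $x$ of radius at most $2r/t$.
We compare with the same formula in $\IR^{n+1}$ and use the Bishop--Gromov inequality on $X$.
This gives
\[ D_r(t,x) \leq 1 - \frac{m(B(x,2r/t))}{V(2r/t)} . \]
The region $\{ t < 2r \}$ has volume $O(r^{n+1})$.
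So $C(X)$ satisfies \eqref{eq:H}, and Theorem~\ref{Thm:structure} applies in dimension $n+1$.

The singular set of $C(X)$ is invariant under dilations and has Minkowski dimension $\leq n-2$.
On the regular part, the function $t^2$ has constant Laplacian, so it is smooth.
Hence the regular part meets $\{ t=1 \}$ in a smooth hypersurface, whose induced length metric is locally that of $X$.
The cone over this hypersurface is Ricci flat, which means that the hypersurface satisfies $\Ric = (n-1)g$.
Its complement in $X$ has Minkowski dimension $\leq n-3$.
\end{proof}

\begin{thebibliography}{AGS14}
\bibitem[All72]{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).
\bibitem[AGS14]{AGS} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem[AH17]{AH17} L.~Ambrosio, S.~Honda, \emph{New stability results for sequences of metric measure spaces with uniform Ricci bounds from below}, in: Measure theory in non-smooth spaces, De Gruyter, 2017.
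\bibitem[AH18]{AH18} L.~Ambrosio, S.~Honda, \emph{Local spectral convergence in $\RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).
\bibitem[And90]{And} M.~T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem[ABS19]{ABS} G.~Antonelli, E.~Bru\`e, D.~Semola, \emph{Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces}, Anal. Geom. Metr. Spaces 7 (2019).
\bibitem[Bam17]{Bam17} R.~H. Bamler, \emph{Structure theory of singular spaces}, J. Funct. Anal. 272 (2017).
\bibitem[Bam18]{Bam18} R.~H. Bamler, \emph{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math. 188 (2018); arXiv:1603.05235.
\bibitem[Bam20]{Bam20} R.~H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.
\bibitem[BG89]{BG} L.~Boccardo, T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
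\bibitem[Bra78]{Bra} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.
\bibitem[CC96]{CC96} J.~Cheeger, T.~H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).
\bibitem[CC97]{CC97} J.~Cheeger, T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).
\bibitem[CJN21]{CJN} J.~Cheeger, W.~Jiang, A.~Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. 193 (2021).
\bibitem[CN13]{CN13} J.~Cheeger, A.~Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013).
\bibitem[CN15]{CN15} J.~Cheeger, A.~Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).
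\bibitem[DG18]{DG} G.~De Philippis, N.~Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem[ES21]{ES} M.~Erbar, K.-T. Sturm, \emph{Rigidity of cones with bounded Ricci curvature}, J. Eur. Math. Soc. 23 (2021).
\bibitem[Gig15]{Gig15} N.~Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem[Gig18]{Gig18} N.~Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem[Han18]{Han} B.-X. Han, \emph{Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).
\bibitem[Jia14]{Jia} R.~Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).
\bibitem[KLP21]{KLP} V.~Kapovitch, A.~Lytchak, A.~Petrunin, \emph{Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021).
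\bibitem[KM21]{KM} V.~Kapovitch, A.~Mondino, \emph{On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces}, Geom. Topol. 25 (2021).
\bibitem[Ket15]{Ket} C.~Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. 103 (2015).
\bibitem[KL16]{KL} Y.~Kitabeppu, S.~Lakzian, \emph{Characterization of low dimensional $\RCD^*(K,N)$ spaces}, Anal. Geom. Metr. Spaces 4 (2016).
\bibitem[Lie93]{Lie} G.~M. Lieberman, \emph{Sharp forms of estimates for subsolutions and supersolutions of quasilinear elliptic equations involving measures}, Comm. Partial Differential Equations 18 (1993).
\bibitem[MN19]{MN} A.~Mondino, A.~Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Nab13]{Nab} A.~Naber, \emph{Characterizations of bounded Ricci curvature on smooth and nonsmooth spaces}, arXiv:1306.6512.
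\bibitem[OA26a]{OAa} OpenAI, \emph{A closed Ricci flow with bounded scalar curvature and finite-time curvature blowup}, preprint, github.com/openai/math, 2026.
\bibitem[OA26b]{OAb} OpenAI, \emph{Bounded scalar curvature and smooth extension of four-dimensional Ricci flow}, preprint, github.com/openai/math, 2026.
\bibitem[Raj12]{Raj} T.~Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem[Sav14]{Sav} G.~Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem[Stu21]{Stu} K.-T. Sturm, \emph{Remarks about synthetic upper Ricci bounds for metric measure spaces}, Tohoku Math. J. 73 (2021).
\end{thebibliography}

\end{document}
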